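\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cycl}{\mathrm{cycl.}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
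\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{center}
{\LARGE Quantization and $L_\infty$-formality fail for\\[2pt]
polynomial algebras in infinitely many variables}

\vspace{1.2em}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We ask whether Kontsevich's quantization theorem remains true for polynomial algebras in infinitely many variables over a field of characteristic $0$. The answer is negative. We give an explicit homogeneous quadratic Poisson bracket, and a simple Poisson algebra, which have NO associative quantization modulo $\hbar^5$. Both the degree and the order are the smallest possible. It follows that the Hochschild complex of a symmetric algebra $\cS V$ is formal if and only if $V$ is finite-dimensional.
\end{abstract}

\section*{Introduction}

By Kontsevich's formality theorem \cite{K03} (see also \cite{T98}), every Poisson bracket on the symmetric algebra $\cS V$ of a finite-dimensional vector space $V$ in characteristic $0$ comes from an associative deformation of $\cS V$. The statement makes sense for every $V$, and for constant and linear brackets it holds in every dimension, by the Poincar\'e--Birkhoff--Witt theorem. Kontsevich's formula, however, contains graphs with oriented cycles, or \emph{wheels}. These stand for traces, which are meaningless if $V$ is infinite-dimensional.

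Penkava and Vanhaecke \cite{PV00} quantized polynomial Poisson algebras up to order $3$. They found an obstruction at order $4$ and cancelled it by a correction which contains a trace. Shoikhet \cite{S18} constructed an $L_\infty$-model for the Hochschild complex in infinite dimension in which higher brackets appear. Dito \cite{D15} and Willwacher \cite{W14} proved that no universal quantization formula without wheels exists. It is in this sense that formality is usually said to fail in infinite dimension. But these theorems concern \emph{formulas}. They leave open whether each individual bracket can be quantized by some choice of cochains, and whether the Hochschild complex is formal through a map not given by graphs. The non-quantizable Poisson algebras of Mathieu \cite{M97} have nilpotent elements, and to our knowledge no example on a polynomial algebra was known. The purpose of this paper is to decide both questions.

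Our first main result, Theorem \ref{TQuadratic}, says that for every infinite-dimensional $V$ there is a \emph{homogeneous quadratic} Poisson bracket on $\cS V$ which can NOT be quantized, not even modulo $\hbar^5$. No condition of locality, parity or homogeneity is imposed on the quantization. In particular the quantization problem for quadratic brackets, which goes back to Drinfeld \cite{Dr92}, has a negative answer in infinite dimension. As a consequence, the Hochschild complex of $\cS V$ is formal precisely when $\dim V<\infty$.

The second main result, Theorem \ref{TSimple}, shows that the failure is not caused by singular symplectic leaves: there is a non-quantizable polynomial Poisson algebra which has no Poisson ideals other than $0$ and itself.

We take our method from the formality checks of Bordemann, Elchinger, Gutt and Makhlouf \cite{BEGM18}. They write down a cocycle for the first obstruction, and show that it is not exact by evaluating it on a few elements for which all possible correction terms can be controlled. For the free algebra they reduce the obstruction to a \emph{scalar $3$-cocycle on the Lie algebra of outer derivations}. We apply both ideas to the first obstruction for $\cS V$, a trivector field $\Theta$. One difficulty is new: $\Theta$ only has to be exact up to the Schouten square of an arbitrary Poisson $2$-cocycle. We control this term by adding variables which make certain Euler fields Hamiltonian.

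The paper has the following plan. Section \ref{SecQuant} derives the equation which every quantization has to satisfy, and shows how Euler fields restrict its solutions. In Section \ref{SecFree} we build the quadratic example from a free Lie algebra and evaluate the equation on three generators. In Section \ref{SecOuter} we build the simple example, where $\Theta$ gives a scalar $3$-class. The Appendix contains a homology computation needed for the second example.

\section{Quantization of polynomial algebras}\label{SecQuant}

\subsection{Generalities}

Let $\K$ be a field of characteristic $0$, let $V$ be a vector space of any dimension, and put $P=\cS V$. A \emph{$p$-vector field} is an alternating $p$-linear map from $P$ to $P$ which is a derivation in each argument. Restriction to $V$ identifies the $p$-vector fields with $\Hom(\Lambda^pV,P)$. They extend uniquely to any localization of $P$. For two bivector fields we set
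\[
(\pi\circ\pi')(f,g,h)=\pi\big(f,\pi'(g,h)\big)+\cycl
\]
Then $\pi\circ\pi$ is a trivector field, and $\pi=\{~,~\}$ is a \emph{Poisson bracket} iff $\pi\circ\pi=0$. The bracket is called \emph{quadratic} if $\pi(V,V)\subset\cS^2V$.

\begin{defi}
A \emph{quantization of order $N$} of $\pi$ is an associative $\K[\hbar]$-bilinear product $*$ on $P[\hbar]/(\hbar^{N+1})$ such that for all $f,g\in P$
\[
f*g\equiv fg \bmod \hbar,\qquad f*g-g*f\equiv\hbar\{f,g\}\bmod\hbar^2 .
\]
\end{defi}

Like every deformation of a unital algebra, such a product has a unit. The Hochschild complex of $P$ consists of all multilinear maps from $P$ to $P$. With the Gerstenhaber bracket $[~,~]_G$ it is a differential graded Lie algebra. It is called \emph{formal} if there is an $L_\infty$-quasi-isomorphism to it from its cohomology, equipped with the induced bracket. We recall the following standard fact.

\begin{lemma}\label{LFormal}
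If the Hochschild complex of $P$ is formal, then every Poisson bracket on $P$ has quantizations of all orders.
\end{lemma}

\begin{proof}
The Koszul resolution $P\otimes\Lambda V\otimes P$ exists in every dimension. It shows that a Hochschild cocycle is exact iff its antisymmetrization vanishes on $V$. A Poisson bracket $\pi$ is a cocycle, and the antisymmetrization of $[\pi,\pi]_G$ is a multiple of $\pi\circ\pi$. Hence the class $c$ of $\frac12\pi$ satisfies $[c,c]=0$.

Let $\varphi$ be a formality map. Its linear part induces a Lie algebra automorphism of the cohomology, which we may assume to be the identity. The image of the Maurer--Cartan element $\hbar c$ under $\varphi$ is then a formal associative deformation of $P$. Its first order term is $\frac12\pi$ plus a coboundary, and $2$-coboundaries are symmetric.
\end{proof}

\subsection{Low orders and a characteristic trivector field}

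The computation in this Subsection is a variant of the one in \cite{PV00}. We need it in a form which applies to every quantization.

In an associative algebra, write $\Sym(u_1,\dots,u_r)$ for the average of the products of the $u_i$ over all orderings. Let $T$ be the free associative algebra on letters $u_1,\dots,u_r,v_1,\dots,v_m$. It is the enveloping algebra of a free Lie algebra. Hence $T=\bigoplus_dT_d$, where $T_d$ is spanned by the symmetrized products of Lie monomials having $d$ brackets in total. Reversal of words acts on $T_d$ by $(-1)^d$. The element
\begin{equation}\label{EqDelta}
\Sym\big(u_1,\dots,u_r,\Sym(v_1,\dots,v_m)\big)-\Sym(u_1,\dots,u_r,v_1,\dots,v_m)
\end{equation}
is fixed by reversal and vanishes if the letters commute. So it lies in $T_2\oplus T_4\oplus\cdots$.

In the $T_2$-component of \eqref{EqDelta}, replace commutators by Poisson brackets and symmetrized products by commutative ones. This gives an expression
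\[
\rho(u_1,\dots,u_r;v_1\cdots v_m)
\]
which can be evaluated in any Poisson algebra. It is multilinear, symmetric in the $u_i$ and in the $v_j$, and zero for $r=0$. Expanding \eqref{EqDelta} for $r=1$, $m=2$ we find
\begin{equation}\label{EqRho}
\rho(c;ab)=\tfrac1{12}\big(\{a,\{b,c\}\}+\{b,\{a,c\}\}\big).
\end{equation}
Now fix a Poisson bracket $\pi$ on $P$. For $u_i\in V$ we extend $\rho$ linearly in its last argument from monomials to all of $P$. For a derivation $X$ of $P$, define a linear map $R_X:P\to P$ by
\[
R_X(u_1\cdots u_r)=\sum_{i=1}^r\rho(u_1,\dots,\widehat{u_i},\dots,u_r;Xu_i)\qquad(u_i\in V).
\]

\begin{lemma}\label{LReorder}
Let $B$ be a quantization of order $2$ of $\pi$. Let $\omega:P[\hbar]/(\hbar^3)\to B$ be the $\K[\hbar]$-linear bijection which sends $u_1\cdots u_r$ to the symmetrized $*$-product of $u_1,\dots,u_r\in V$. Let $D$ be a $\K[\hbar]$-linear derivation of $B$, and let $X=X_0+\hbar X_1+\hbar^2X_2$ be the derivation of the commutative algebra $P[\hbar]/(\hbar^3)$ with $\omega(Xu)=Du$ for $u\in V$. Then
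\[
D\omega(F)=\omega\big(XF+\hbar^2R_{X_0}F\big)\qquad\text{for all }F.
\]
\end{lemma}

\begin{proof}
By the Leibniz rule,
\[
D\omega(u_1\cdots u_r)=\sum_i\Sym\big(u_1,\dots,\widehat{u_i},\dots,u_r,\omega(Xu_i)\big).
\]
Write each $Xu_i$ as a sum of monomials and use \eqref{EqDelta}. Modulo $\hbar^{d+1}$, the value in $B$ of an element of $T_d$ is $\hbar^d$ times its Poisson value in $P$. Since $\hbar^3=0$, only $T_2$ and $X_0$ contribute to the correction.
\end{proof}

We call \emph{characteristic trivector field} of $\pi$ the trivector field given on $u,v,w\in V$ by
\begin{equation}\label{EqTheta}
\Theta(u,v,w)=R_{\{u,\,\cdot\,\}}\big(\{v,w\}\big)+\cycl
\end{equation}

\begin{prop}\label{PObstruction}
If $\pi$ has a quantization of order $4$, then there are bivector fields $\pi_1,\pi_2$ such that $\Pi=\pi+\hbar\pi_1+\hbar^2\pi_2$ satisfies
\begin{equation}\label{EqMain}
\Pi\circ\Pi+\hbar^2\,\Theta\equiv0\mod\hbar^3 .
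\end{equation}
\end{prop}

\begin{proof}
Let $B$ be the reduction of the quantization modulo $\hbar^3$. The commutator divided by $\hbar$ gives an operation $\{~,~\}_*$ on $B$ which is a derivation in each argument. The Jacobi identity of the commutator holds modulo $\hbar^5$, so $\{~,~\}_*$ satisfies the Jacobi identity in $B$.

Define $\Pi$ on $V$ by $\omega(\Pi(u,v))=\{u,v\}_*$. Lemma \ref{LReorder}, applied to $D=\{u,\cdot\}_*$, gives
\[
\{u,\{v,w\}_*\}_*=\omega\Big(\Pi\big(u,\Pi(v,w)\big)+\hbar^2R_{\{u,\,\cdot\,\}}\{v,w\}\Big).
\]
The cyclic sum proves \eqref{EqMain} on $V$, and hence everywhere.
\end{proof}

\subsection{Hamiltonian Euler fields}

Suppose that $V$ is graded by $\Z^r$ and that $\pi$ preserves this grading. We call the degree the \emph{weight}; no signs are attached to it. By \eqref{EqTheta}, $\Theta$ has weight $0$. Let $P'$ be either $P$ or its localization at a variable of weight $0$.

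\begin{lemma}\label{LEuler}
Suppose that there are $h_1,\dots,h_r\in P'$ of weight $0$ with $\{h_i,f\}=\mu_if$ for all $f$ of weight $\mu$. If \eqref{EqMain} has a solution, then it has a solution on $P'$ for which $\pi_1$ and $\pi_2$ have weight $0$.
\end{lemma}

\begin{proof}
Write $\pi_1=\sum_\mu\pi_1^\mu$ as the sum of its homogeneous components. The sum is finite on each pair of arguments. By \eqref{EqMain} we have $\pi\circ\pi_1^\mu+\pi_1^\mu\circ\pi=0$ for each $\mu$.

For $\mu\neq0$ choose $i$ with $\mu_i\ne0$, and put $h_\mu=h_i/\mu_i$ and $E_\mu=\pi_1^\mu(h_\mu,\cdot)$. Evaluated on $(h_\mu,f,g)$, the preceding identity reads
\[
\pi_1^\mu(f,g)+E_\mu\{f,g\}-\{E_\mu f,g\}-\{f,E_\mu g\}=0 .
\]
The sum $E=\sum_{\mu\neq0}E_\mu$ is finite on each element, so it is a derivation of $P'$. Replace $\Pi$ by
\begin{equation}\label{EqGauge}
(f,g)\longmapsto e^{\hbar E}\,\Pi\big(e^{-\hbar E}f,e^{-\hbar E}g\big).
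\end{equation}
This does not change $\Pi\circ\Pi$ modulo $\hbar^3$, since $\Pi\circ\Pi$ is divisible by $\hbar^2$. The new first order term is $\pi_1^0$. Finally, the weight $0$ part of \eqref{EqMain} shows that $\pi_2$ may be replaced by its component of weight $0$.
\end{proof}

\section{Free Lie algebra: a quadratic bracket}\label{SecFree}

Let $(i,j)$ run through the pairs $(1,2)$, $(2,3)$, $(3,1)$, and let $\cL$ be the free Lie algebra on the ten letters
\[
b,\qquad a_1,a_2,a_3,\qquad n_1,n_2,n_3,\qquad m_{12},m_{23},m_{31}.
\]
We equip $\cS\cL$ with its linear Poisson bracket. Since $\cL$ is free, any map from the letters to $\cS^2\cL$ extends uniquely to a $1$-cocycle $\cL\to\cS^2\cL$, and hence to a Poisson derivation of $\cS\cL$. Define two such derivations by
\begin{equation}\label{EqXY}
X(n_i)=a_ib,\qquad Y(m_{ij})=n_ia_j-n_ja_i,
\end{equation}
each of them being zero on all other letters. We have $XY(m_{ij})=a_iba_j-a_jba_i=0$. So $[X,Y]$ vanishes on all letters, whence $[X,Y]=0$.

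Let $x,y$ be two new variables, and denote the standard basis of $\Z^6$ by $\alpha_1,\alpha_2,\alpha_3,\beta,\xi,\eta$. We assign the weights
\[
\begin{array}{c|c|c|c|c|c}
a_i&b&x&y&n_i&m_{ij}\\ \hline
\alpha_i&\beta&\xi&\eta&\alpha_i+\beta-\xi&\alpha_i+\alpha_j+\beta-\xi-\eta
\end{array}
\]
Then $X$ has weight $\xi$ and $Y$ has weight $\eta$. Let $\fh$ be the abelian Lie algebra with basis $h_1,\dots,h_6$, where $h_k$ acts on elements of weight $\mu$ as multiplication by $\mu_k$. The Lie algebra $\fh\ltimes(\K x\oplus\K y)$, in which $[x,y]=0$, acts on $\cS\cL$ by Poisson derivations, with $x$ acting as $X$ and $y$ as $Y$. The semidirect product is a Poisson bracket on the symmetric algebra of
\[
V_0=\cL\oplus\K x\oplus\K y\oplus\fh .
\]
It is the sum of a linear bivector field $\pi'$ and a quadratic one $\pi''$. The latter consists of the brackets $\pi''(x,u)=Xu$ and $\pi''(y,u)=Yu$ for $u\in\cL$. Comparing degrees, we see that $\pi'\circ\pi'$, $\pi'\circ\pi''+\pi''\circ\pi'$ and $\pi''\circ\pi''$ vanish separately.

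Finally, let $Z$ be any nonzero vector space of central variables, and fix $0\neq z\in Z$. We give $\fh$ and $Z$ the weight $0$. Then
\begin{equation}\label{EqQuadratic}
\pi=z\pi'+\pi''
\end{equation}
is a quadratic Poisson bracket on $\cS V$, where $V=V_0\oplus Z$. Since $V_0$ has countable dimension, every infinite dimension occurs for a suitable $Z$.

\begin{theorem}\label{TQuadratic}
Let $V$ be an infinite-dimensional vector space over $\K$.
\begin{enumerate}
\item The quadratic Poisson bracket \eqref{EqQuadratic} on $\cS V$ has NO quantization of order $4$.
\item The Hochschild complex of $\cS V$ is NOT formal.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{1.} Suppose that there is a quantization of order $4$. In $P'=\cS V[z^{-1}]$ the elements $h_k/z$ satisfy the hypothesis of Lemma \ref{LEuler}. Together with Proposition \ref{PObstruction} this gives a solution $\Pi$ of \eqref{EqMain} on $P'$ of weight $0$. We shall evaluate \eqref{EqMain} on $(x,y,m_{ij})$ modulo the ideal $J=(x,y)$. Note that
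\[
P'/J=C\otimes\cS\cL,\qquad\text{where }C=\cS(\fh\oplus Z)[z^{-1}].
\]

We first compute $\Theta$. Since $\{x,y\}=\{m_{ij},x\}=0$, only one term of \eqref{EqTheta} remains. By \eqref{EqRho} and the Jacobi identity,
\begin{equation}\label{EqThetaValue}
\Theta(x,y,m_{ij})=\rho(a_j;a_ib)-\rho(a_i;a_jb)
=\tfrac14\{b,\{a_i,a_j\}\}=\tfrac14z^2\,[b,[a_i,a_j]].
\end{equation}

Next we look at the three terms of $(\Pi\circ\Pi)(x,y,m_{ij})$. The only variable whose weight has a positive $\xi$-coordinate is $x$, and the only one with a positive $\eta$-coordinate is $y$. Hence $\Pi(x,y)$ is divisible by $xy$, and so $\Pi(m_{ij},\Pi(x,y))\in J$.

The weight of $\Pi(m_{ij},x)$ has $\xi$-coordinate $0$ and $\eta$-coordinate $-1$. Every variable with negative $\eta$-coordinate has negative $\xi$-coordinate, so $\Pi(m_{ij},x)$ is divisible by $x$. As $\Pi(y,x)$ is divisible by $x$ too, we get $\Pi(y,\Pi(m_{ij},x))\in J$.

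For the remaining term, observe that $\Pi(x,\cdot)$ preserves $J$. It induces a derivation $D=D_0+\hbar D_1+\hbar^2D_2$ of weight $\xi$ on the quotient. No weight of $C\otimes\cS\cL$ has a positive $\xi$-coordinate, so $D$ kills $C$ and the letters $a_k$. In particular $D$ is $C$-linear, and $D_0=X$. Write
\[
\Pi(y,m_{ij})\equiv F_0+\hbar F_1+\hbar^2F_2 \bmod J,\qquad F_0=n_ia_j-n_ja_i .
\]
Equation \eqref{EqMain} now gives
\begin{align}
XF_1+D_1F_0&=0,\label{EqFirst}\\
XF_2+D_1F_1+D_2F_0&=-\tfrac14z^2\,[b,[a_i,a_j]].\label{EqSecond}
\end{align}

The element $D_kn_i$ has weight $\alpha_i+\beta$, so it is a $C$-linear combination of $a_ib$ and $[a_i,b]$. The element $F_k$ has weight $\alpha_i+\alpha_j+\beta-\xi$, so it is a $C$-linear combination of
\[
n_ia_j,\quad n_ja_i,\quad[n_i,a_j],\quad[n_j,a_i].
\]
Let $s_i\in C$ be the coefficient of $[a_i,b]$ in $D_1n_i$. Let $\lambda,\lambda'\in C$ be the coefficients of $[n_i,a_j]$ and $[n_j,a_i]$ in $F_1$. Since $X[n_i,a_j]=[a_i,a_j]\,b-[a_j,b]\,a_i$, the component of \eqref{EqFirst} in $C\otimes\cS^2\cL$ is
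\[
(\lambda-\lambda')\,[a_i,a_j]\,b+(s_i-\lambda')\,[a_i,b]\,a_j-(s_j+\lambda)\,[a_j,b]\,a_i=0 .
\]
Thus $s_i=\lambda'=\lambda=-s_j$. Going through the three pairs we find $s_1=-s_2=s_3=-s_1$. So all the $s_i$ vanish, and $\lambda=\lambda'=0$.

It follows that $F_1$, like $F_0$, is a combination of $n_ia_j$ and $n_ja_i$. Hence $D_1F_1$ and $D_2F_0$ lie in $C\otimes\cS^{\geq2}\cL$. So does $XF_2$, because $X\cL\subset\cS^2\cL$. But the right hand side of \eqref{EqSecond} is a nonzero element of $C\otimes\cL$. This is a contradiction.

\textbf{2.} This follows from the first part and Lemma \ref{LFormal}.
\end{proof}

For finite-dimensional $V$ the Hochschild complex of $\cS V$ is formal \cite{K03,T98}. We therefore obtain the following

\begin{cor}
The Hochschild complex of $\cS V$ is formal if and only if $\dim V<\infty$.
\end{cor}

\begin{remark}
The proof has a simple meaning. The identity $(a_ib)a_j=a_i(ba_j)$, which makes $X$ and $Y$ commute, survives in the free associative algebra if $a_i$ and $a_j$ are put on opposite sides of $b$. This cannot be done for all three pairs at once. Equation \eqref{EqFirst} then forces the symmetrized product, which is not associative.
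\end{remark}

\begin{remark}
The Theorem is sharp in two respects. Brackets with $\pi(V,V)\subset\K\oplus V$ are quantized by the twisted enveloping algebras of Sridharan \cite{Sr61}, so the degree cannot be lowered. Moreover, every Poisson bracket on a polynomial algebra has a quantization of order $3$ \cite{PV00}, given by a formula without traces.
\end{remark}

\section{Outer derivations: a simple Poisson algebra}\label{SecOuter}

The bracket \eqref{EqQuadratic} vanishes at the origin and has many Poisson ideals. We now give an example which has none. Here the obstruction is a scalar $3$-class of a Lie algebra of outer derivations, as it is for the free algebra in \cite[Section 4]{BEGM18}.

\subsection{Locally finite Hamiltonians}

Let $I=\N\times\N$. We call a subset of $I$ \emph{bounded} if it is contained in $I_N=\N\times\{0,\dots,N\}$ for some $N$. Let $W$ be the vector space with basis $q_{i,s},p_{i,s}$, where $i\in\{1,2,3\}$ and $s\in I$. Equip $\cO=\cS W$ with the canonical bracket, for which $\{q_{i,s},p_{i,s}\}=1$ and all other pairs of variables commute. Give $p_{i,s}$ the weight $e_i\in\Z^3$ and $q_{i,s}$ the weight $-e_i$, and put
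\[
\Gamma=\{\mu\in\Z^3:\ \mu_1\equiv\mu_2\equiv\mu_3\bmod2\}.
\]
No variable has its weight in $\Gamma$.

A formal linear combination of monomials is called \emph{locally finite} if its degree is bounded and each variable occurs in only finitely many of its terms. Consider the locally finite sums of nonconstant monomials with weights in $\Gamma$. All their terms have degree at least $2$. If $H$ and $H'$ are two such sums, then a given variable occurs in only finitely many of the products of partial derivatives which make up $\{H,H'\}$. Hence these sums form a Lie algebra. It acts on $\cO$ by Poisson derivations. We need three of its subalgebras:
\begin{itemize}
\item $\ff$, consisting of the finite sums; it is an ideal;
\item $\fb$, consisting of the sums whose indices $s$ lie in a bounded set;
\item $\fs\cong\mathfrak{sl}(2,\K)^3$, spanned by $\sum_sq_{i,s}^2$, $\sum_sp_{i,s}^2$ and $h_i=\sum_sq_{i,s}p_{i,s}$, where $s$ runs through $I$.
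\end{itemize}
The element $h_i$ acts on elements of weight $\mu$ as multiplication by $\mu_i$. From now on Lie algebra (co)homology has trivial coefficients.

\begin{lemma}\label{LK}
With these notations the following holds.
\begin{enumerate}
\item There is a Lie algebra $\fk$ of countable dimension with $\fs+\ff\subset\fk\subset\fs+\fb$ and $H_1(\fk)=H_2(\fk)=0$.
\item The Lie algebra of outer derivations $\fg=\fk/\ff$ satisfies $H^2(\fg)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{1.} By Lemma \ref{LSwindle} of the Appendix, $H_1(\fb)=H_2(\fb)=0$. The Hochschild--Serre spectral sequence and the Whitehead Lemmas give the same for $\fs\ltimes\fb$.

Start with $\fk_0=\fs+\ff$. If $\fk_n$ has countable dimension, then its $1$-cycles and $2$-cycles all become boundaries in some larger subalgebra $\fk_{n+1}$ of countable dimension. The union of the $\fk_n$ has the required properties.

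\textbf{2.} We first show $\ff=[\ff,\ff]$. If a monomial $M\in\ff$ has different degrees in two conjugate variables $q,p$, it is a multiple of $\{qp,M\}$. Otherwise $M=q^kp^kM'$ with $k\geq1$ and $M'$ free of $q,p$, and $M$ is a multiple of $\{q^2,q^{k-1}p^{k+1}M'\}$.

Since $H^2(\fk)=H_2(\fk)^*=0$, the pull-back to $\fk$ of a $2$-cocycle of $\fg$ has the form $\lambda(\{~,~\})$ with $\lambda\in\fk^*$. The form $\lambda$ kills $[\ff,\ff]=\ff$, so it descends to $\fg$.
\end{proof}

As $\fk$ contains the $h_i$, it is graded by $\Gamma$. Choose a linear section $a\mapsto H_a$ of $\fk\to\fg$ which preserves weights and is the identity on $\fs$. Define $\phi:\Lambda^2\fg\to\ff$ by
\[
\{H_a,H_b\}=H_{[a,b]}+\phi(a,b).
\]

\subsection{A scalar $3$-class}

Let $\Lambda_k$ denote the $k$th power of the bidifferential operator which defines the bracket of $\cO$. The commutator of the Moyal product is
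\begin{equation}\label{EqMoyal}
\hbar\Lambda_1+\tfrac1{24}\hbar^3\Lambda_3+O(\hbar^5).
\end{equation}
For $H\in\fk$ and $f\in\ff$ put
\[
\theta(H,f)=-\theta(f,H)=\tfrac1{24}\Lambda_3(H,f)(0).
\]
For an alternating bilinear form $\zeta$ on a Lie algebra, write $\delta\zeta(a,b,c)=\zeta(a,[b,c])+\cycl$ We have
\begin{equation}\label{EqThetaCocycle}
\delta\theta(H,H',f)=0\qquad\text{for }H,H'\in\fk,\ f\in\ff .
\end{equation}
Indeed, only finitely many terms of $H$ and $H'$ contribute, so we may assume that they are polynomials. Then \eqref{EqThetaCocycle} is the Jacobi identity for \eqref{EqMoyal} at order $\hbar^4$, evaluated at the origin. The terms $\{H,\Lambda_3(H',f)\}+\cycl$ vanish there because $H,H',f$ have no linear part.

\begin{prop}\label{PSigma}
The formula
\[
\sigma(a,b,c)=\theta\big(H_a,\phi(b,c)\big)+\cycl
\]
defines a scalar $3$-cocycle of $\fg$ which is NOT a coboundary.
\end{prop}

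\begin{proof}
For any $\zeta:\Lambda^2\fg\to\K$, extend $\theta$ to an alternating form $\theta_\zeta$ on $\fk$ by setting $\theta_\zeta(H_a,H_b)=\zeta(a,b)$. By \eqref{EqThetaCocycle}, $\delta\theta_\zeta$ is the pull-back of $\sigma+\delta\zeta$. In particular $\sigma$ is a cocycle.

Suppose that $\sigma+\delta\zeta=0$. Then $\theta_\zeta$ is a $2$-cocycle of $\fk$. As $H_2(\fk)=0$, it vanishes on all $2$-cycles. We exhibit a cycle on which it does not, by a variant of Groenewold's computation \cite{G46}.

Fix $s\in I$ and drop it from the notation. Let $M$ run through
\[
q_1q_2q_3,\quad q_1p_2p_3,\quad p_1q_2p_3,\quad p_1p_2q_3,
\]
and let $\bar M$ be obtained from $M$ by exchanging $q$ and $p$. All these monomials lie in $\ff$. Put $t_i=q_ip_i$, and put $\epsilon_i=1$ if $q_i$ divides $M$ and $\epsilon_i=-1$ otherwise. Then
\[
\{M,\bar M\}=\epsilon_1t_2t_3+\epsilon_2t_1t_3+\epsilon_3t_1t_2,\qquad
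\theta(M,\bar M)=\tfrac14\epsilon_1\epsilon_2\epsilon_3=\tfrac14 .
\]
Each $\epsilon_i$ sums to zero over the four monomials. So $\sum_MM\wedge\bar M$ is a $2$-cycle, and $\theta_\zeta$ takes the value $1$ on it.
\end{proof}

\subsection{The Poisson algebra}

Let $V=\fg\oplus W$ and $P=\cS V=\cS\fg\otimes\cO$. We extend the bracket of $\cO$ to a bivector field $\pi$ on $P$ by
\begin{equation}\label{EqSimple}
\{a,w\}=\{H_a,w\},\qquad\{a,b\}=[a,b]+\phi(a,b)\qquad(a,b\in\fg,\ w\in W).
\end{equation}
The map $H_a\mapsto a$ identifies the Lie algebra $\fk+\cO$ with the subspace $\fg\oplus\cO$ of $P$, and it respects the brackets. Hence the Jacobi identity holds on $V$, and $\pi$ is a Poisson bracket.

\begin{theorem}\label{TSimple}
Equip the polynomial algebra $P$ in countably many variables with the bracket \eqref{EqSimple}.
\begin{enumerate}
\item The only Poisson ideals of $P$ are $0$ and $P$.
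\item The bracket has NO quantization of order $4$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{1.} In a nonzero Poisson ideal choose a nonzero element $F=F_d+F_{d-1}+\cdots$ with $F_k\in\cS^k\fg\otimes\cO$ and $d$ minimal. The operators $\{w,\cdot\}$, $w\in W$, act on the top component as partial derivatives in the second factor. Applying them, we may assume $F_d\in\cS^d\fg$. Then $\{w,F\}=0$ for all $w\in W$, by minimality.

Suppose $d>0$, and let $a$ run through a basis of $\fg$. In degree $d-1$, the equations $\{w,F\}=0$ say that all partial derivatives in the second factor of
\[
F_{d-1}+\sum_a\frac{\partial F_d}{\partial a}\otimes H_a
\]
vanish. The $H_a$ are linearly independent modulo $\cO$, so all $\partial F_d/\partial a$ vanish, which is absurd. Hence $d=0$, and $F$ is a nonzero constant.

\textbf{2.} Let $\varepsilon:P\to\K$ denote the constant term. We first show that
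\begin{equation}\label{EqThetaSigma}
\varepsilon\,\Theta(a,b,c)=\sigma(a,b,c)\qquad\text{for }a,b,c\in\fg .
\end{equation}
The map $R_{\{a,\,\cdot\,\}}$ vanishes on $V$. For $f\in\cO$, the element $R_{\{a,\,\cdot\,\}}f$ is computed inside $\cO$. It does not change if $H_a$ is replaced by a sufficiently large finite partial sum $H$. Apply Lemma \ref{LReorder} to the Moyal product on $\cO$, for which $\omega$ is the identity, and to the derivation $D=\{H,\cdot\}+\frac1{24}\hbar^2\Lambda_3(H,\cdot)$. Here $X=\{H,\cdot\}$, and we get $R_{\{a,\,\cdot\,\}}f=\frac1{24}\Lambda_3(H_a,f)$. For $f=\phi(b,c)$ this gives \eqref{EqThetaSigma}.

Now suppose that there is a quantization of order $4$. The elements $h_i\in\fg$ satisfy the hypothesis of Lemma \ref{LEuler}, so \eqref{EqMain} has a solution of weight $0$. Put $\pi_0=\pi$, and let $\gamma_k(u,v)=\varepsilon\pi_k(u,v)$ for $u,v\in V$. If $F\in P$ has linear part $F^{(1)}$, then
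\[
\varepsilon\pi_k(u,F)=\gamma_k(u,F^{(1)}).
\]
The weights of $\fg$ lie in $\Gamma$ and those of $W$ do not, so $\gamma_k(\fg,W)=0$ for all $k$. Since $\phi$ has neither constant nor linear terms, we have $\gamma_0(\fg,V)=0$, and the linear part of $\{b,c\}$ is $[b,c]$.

Evaluate \eqref{EqMain} on three elements of $\fg$ and apply $\varepsilon$. At order $\hbar$ we get $\delta\gamma_1=0$ on $\fg$. By Lemma \ref{LK}, $\gamma_1(a,b)=\lambda([a,b])$ for some $\lambda\in\fg^*$, which may be chosen of weight $0$. Let $E$ be the derivation of $P$ with $Ea=-\lambda(a)$ and $EW=0$. The transformation \eqref{EqGauge} gives a new solution of weight $0$, and it adds $-\lambda([a,b])$ to $\pi_1(a,b)$. So we may assume $\gamma_1(\fg,V)=0$.

At order $\hbar^2$, the terms $\pi_0\circ\pi_2$ and $\pi_1\circ\pi_1$ now have no constant part on $\fg$. By \eqref{EqThetaSigma}, what remains is
\[
\delta\gamma_2+\sigma=0 .
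\]
This contradicts Proposition \ref{PSigma}.
\end{proof}

\appendix

\section{An Eilenberg swindle}

The following argument is a Lie algebra version of the proof that cone rings are acyclic in algebraic $K$-theory, see Wagoner \cite{Wa72}.

\begin{lemma}\label{LSwindle}
We have $H_1(\fb)=H_2(\fb)=0$.
\end{lemma}

\begin{proof}
For a bounded set $A\subset I$, let $\fb(A)$ be the subalgebra of sums whose indices $s$ lie in $A$. An injection $\tau:A\to I$ with bounded image defines a Lie algebra morphism $\tau_*:\fb(A)\to\fb$ by renaming the variables.

\emph{The morphism $\tau_*$ induces the same map in homology as the inclusion.} By factoring $\tau$ through a third bounded set, we may assume that $A$ and $\tau(A)$ are disjoint. Consider the elements of $\fb$
\[
e=-\sum_{i,\ s\in A}q_{i,\tau s}\,p_{i,s},\qquad e'=\sum_{i,\ s\in A}q_{i,s}\,p_{i,\tau s}.
\]
The operators $\ad e$ and $\ad e'$ have square zero on $W$. They are locally nilpotent on $\fb$, because every element of $\fb$ has bounded degree. Inner derivations act by zero on homology, so their exponentials act as the identity. For $s\in A$ the automorphism
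\[
\exp(\ad e)\exp(\ad e')\exp(\ad e)
\]
sends $q_{i,s}$ to $q_{i,\tau s}$ and $p_{i,s}$ to $p_{i,\tau s}$. It therefore restricts to $\tau_*$ on $\fb(A)$, which proves the claim.

Now let $c$ be a cycle of $\fb$ of degree $1$ or $2$. It is a cycle of $\fb(I_N)$ for some $N$. Choose injections $\iota_n:I_N\to\N\times\{0\}$, $n\geq0$, with pairwise disjoint images. The infinite sums
\[
\Sigma_0=\sum_{n\geq0}\iota_{n*},\qquad\Sigma_1=\sum_{n\geq1}\iota_{n*}
\]
are Lie algebra morphisms $\fb(I_N)\to\fb$. We have $\Sigma_1=\tau_*\Sigma_0$, where $\tau$ is defined by $\tau\iota_n=\iota_{n+1}$. By the claim,
\begin{equation}\label{EqSwindle}
[\Sigma_0c]=[\Sigma_1c],\qquad[\iota_{0*}c]=[c].
\end{equation}
In degree $1$ we have $\Sigma_0c=\iota_{0*}c+\Sigma_1c$, so $[c]=0$. Thus $\fb=[\fb,\fb]$.

In degree $2$, write $c=\sum_ku_k\wedge v_k$. Since $\fb$ is perfect, we may choose $N$ so large that all $u_k,v_k$ are sums of brackets in $\fb(I_N)$. The difference $\Sigma_0c-\iota_{0*}c-\Sigma_1c$ is then a sum of terms $\{f,f'\}\wedge g$, with $f,f'$ in the image of $\iota_{0*}$ and $g$ in the image of $\Sigma_1$. These two images commute, so each such term is, up to sign, the boundary of $f\wedge f'\wedge g$. Now \eqref{EqSwindle} gives $[c]=0$ again.
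\end{proof}

\begin{thebibliography}{BEGM18}

\bibitem[BEGM18]{BEGM18} M.~Bordemann, O.~Elchinger, S.~Gutt, A.~Makhlouf, \emph{$L_\infty$-Formality check for the Hochschild complex of certain universal enveloping algebras}, arXiv preprint, July 2018.

\bibitem[Di15]{D15} G.~Dito, \emph{The necessity of wheels in universal quantization formulas}, Comm. Math. Phys. \textbf{338} (2015), 523--532.

\bibitem[Dr92]{Dr92} V.~G.~Drinfeld, \emph{On quadratic commutation relations in the quasiclassical case}, Selecta Math. Soviet. \textbf{11} (1992), 317--326.

\bibitem[Gr46]{G46} H.~J.~Groenewold, \emph{On the principles of elementary quantum mechanics}, Physica \textbf{12} (1946), 405--460.

\bibitem[Ko03]{K03} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem[Ma97]{M97} O.~Mathieu, \emph{Homologies associated with Poisson structures}, in: Deformation theory and symplectic geometry (Ascona, 1996), Kluwer, 1997, 177--199.

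\bibitem[PV00]{PV00} M.~Penkava, P.~Vanhaecke, \emph{Deformation quantization of polynomial Poisson algebras}, J. Algebra \textbf{227} (2000), 365--393.

\bibitem[Sh18]{S18} B.~Shoikhet, \emph{An $L_\infty$ algebra structure on polyvector fields}, Selecta Math. (N.S.) \textbf{24} (2018), 1691--1728.

\bibitem[Sr61]{Sr61} R.~Sridharan, \emph{Filtered algebras and representations of Lie algebras}, Trans. Amer. Math. Soc. \textbf{100} (1961), 530--550.

\bibitem[Ta98]{T98} D.~Tamarkin, \emph{Another proof of M.~Kontsevich formality theorem}, arXiv:math/9803025.

\bibitem[Wa72]{Wa72} J.~B.~Wagoner, \emph{Delooping classifying spaces in algebraic $K$-theory}, Topology \textbf{11} (1972), 349--370.

\bibitem[Wi14]{W14} T.~Willwacher, \emph{The obstruction to the existence of a loopless star product}, C. R. Math. Acad. Sci. Paris \textbf{352} (2014), 881--883.

\end{thebibliography}

\end{document}
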